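\documentclass[a4paper,journal,onecolumn,final]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noadjust]{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\SL}{\mathrm{SL}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Rigidity of the Gaussian window and Gabor frame bounds\\ near the critical density}
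\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Gaussian generates a Gabor frame over every lattice of density greater than one, and a totally positive function does so over every rectangular lattice of such density. We prove that the first property characterizes the Gaussians among all even windows in Feichtinger's algebra. Any other even window fails, for each $p\ge1$, on some lattice of density $1+1/p$. Without symmetry, every non-Gaussian window in this algebra fails on a periodic set of density two, which is a converse to the theorem of Lyubarskii, Seip and Wallst\'en. We also find the exact asymptotics of the lower frame bound near the critical density in terms of the Zak transform. For every continuous totally positive window the bound is of the exact order $1-\alpha\beta$, and this yields quantitative decay of the canonical dual window.
\end{abstract}

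\section*{Introduction}

Gabor analysis expands a signal in time-frequency shifts of a single window. For $z=(x,\omega)\in\R^2$ we write
$$\rho(z)g(t)=e^{-\pi ix\omega}e^{2\pi i\omega t}g(t-x),$$
and for a discrete set $\Lambda\subset\R^2$ we put $\cG(g,\Lambda)=\{\rho(\lambda)g\mid\lambda\in\Lambda\}$. Let $A=A(g,\Lambda)\ge0$ and $B=B(g,\Lambda)$ be the best constants in
$$A\|f\|_2^2\le\sum_{\lambda\in\Lambda}|\langle f,\rho(\lambda)g\rangle|^2\le B\|f\|_2^2,\qquad f\in L^2(\R).$$
The system is a frame if $0<A\le B<\infty$. For a lattice $\Lambda$, the signal is then recovered with the canonical dual window $\gamma^\circ=\cS_g^{-1}g$, where $\cS_g$ is the frame operator. The cost of computing $\gamma^\circ$ is governed by $B/A$. For windows in Feichtinger's algebra $M^1$, a frame is possible only if the covolume satisfies $\vol\Lambda<1$ \cite{FK}.

For Gaussians this condition is also sufficient. In fact, by the theorem of Lyubarskii \cite{Ly} and Seip and Wallst\'en \cite{SW}, every separated set of lower Beurling density greater than one gives a frame. The search for other windows of this kind has shaped the subject \cite{G14}, and it led to the totally positive (TP) functions. After the partial results in \cite{GS,GRS,G23}, it was recently proved in \cite{DGLST} that a continuous TP function generates a frame over $\alpha\Z\times\beta\Z$ whenever $\alpha\beta<1$. Kloos, St\"ockler and Gr\"ochenig \cite{KSG}, whose paper is our starting point, showed how to compute with these frames for TP functions of finite type.

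Two questions are left open by this theory. Is any of these windows as good as the Gaussian, once the lattice is not required to be rectangular? And how well conditioned are the frames when the oversampling is small? We answer both. By a Gaussian we mean any function $Ce^{\pi i\tau t^2+bt}$ with $C\ne0$, $b\in\C$ and $\Im\tau>0$.

(i) Fix an integer $p\ge1$. If $g\in M^1$ is even and generates a frame over every lattice of covolume $p/(p+1)$, then $g$ is a Gaussian (Theorem~\ref{thm:even}). In particular, the theorem of \cite{DGLST} does not extend to general lattices for the hyperbolic secant, the two-sided exponential, or any other even TP function except the Gaussians.

(ii) If $g\in M^1$ is arbitrary and its Zak transform has only one zero for every lattice of covolume one, then $g$ is a Gaussian (Theorem~\ref{thm:zak}). Hence the theorem of Lyubarskii, Seip and Wallst\'en holds for no other window in $M^1$.

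(iii) For a sufficiently regular window, let $\Lambda$ approach a lattice of covolume one. If the Zak transform for the limit lattice has a single zero, with Jacobian $J$, then $A(g,\Lambda)/(1-\vol\Lambda)\to|J|/\pi$. If it has several zeros, the lower limit of this quotient is $0$ (Theorem~\ref{thm:limit}).

(iv) For every continuous TP function and every rectangular limit lattice we have $J\neq0$. Thus $A\asymp1-\alpha\beta$, and $\gamma^\circ$ decays exponentially at a rate at least of order $\sqrt{1-\alpha\beta}$ (Theorem~\ref{thm:tp} and Corollary~\ref{cor:dual}).
\medskip

The closest predecessor of (i) is the theorem of Lyubarskii and Nes \cite{LN} that odd windows in $M^1$ never generate frames at covolume $p/(p+1)$. We borrow their use of parity; see also \cite{UZ}. For even windows, parity alone gives no obstruction. Failures were known for particular windows, for instance the Hermite functions \cite{Le17,HLV}, and \cite{FP,LST,Le26} contain recent positive results for polynomial multiples of a Gaussian. Zak transforms with a single zero were studied in \cite{J03,KS,K15,VU}. The linear behavior of $A$ was known for the Gaussian and the hyperbolic secant \cite{BGL}, and for exponential windows and exponential B-splines of order two \cite{KS}, each time by a special method. For general windows, an upper estimate for $A$ was proved in \cite{GRSp}.

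The idea behind (i) and (ii) is that rotations and shears of the lattice extend holomorphically to the unit disc. The hypotheses exclude zeros on the unit circle, and the argument principle then controls the zeros of the Bargmann transform of $g$. The last step goes back to Hudson \cite{Hu}. (A related link between real zeros of fractional Fourier transforms and non-Gaussian states is discussed in \cite{CWDAC}.) The proof of (iii) adapts the harmonic approximation of semiclassical analysis \cite{Si,HS} to the pre-Gramian matrix.

Section~\ref{sec:tools} collects the tools. Section~\ref{sec:rigid} contains the characterizations of the Gaussian, Section~\ref{sec:limit} the asymptotics of the lower frame bound, and Section~\ref{sec:tp} the consequences for TP windows and their duals. Three technical proofs are given in the appendix.

\section{Some tools for Gabor systems over arbitrary lattices}\label{sec:tools}

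The facts recalled here can be found in \cite{G01,Fo,FK}. Let $h_n$ be the orthonormal Hermite functions, with $h_0(t)=\varphi(t)=2^{1/4}e^{-\pi t^2}$. The space $M^1_s$ is defined by the norm $\int_{\R^2}|\langle g,\rho(z)\varphi\rangle|(1+|z|)^s\,dz$, and $M^1=M^1_0$. Functions in $M^1$ are continuous, and $M^1$ embeds into the Wiener space $W$ with norm $\|f\|_W=\sum_n\|f\|_{L^\infty[n,n+1]}$. Therefore, for fixed $x$,
\begin{equation}\label{eq:tail}
\sum_{n\ne0}|f(x+an)|\to0\qquad(a\to\infty),
\end{equation}
uniformly for $f$ in compact subsets of $M^1$.

For $M\in\SL_2(\R)$ there is a unitary metaplectic operator $\mu(M)$, unique up to a phase, with $\mu(M)\rho(z)\mu(M)^{-1}=\rho(Mz)$. Hence
\begin{equation}\label{eq:cov}
A(\mu(M)g,M\Lambda)=A(g,\Lambda).
\end{equation}
These operators preserve parity and the class of Gaussians. With a suitable local choice of phases they act strongly continuously on $M^1_s$. Examples are the dilations $D_ag(t)=a^{1/2}g(at)$, the multiplications by $e^{\pi iut^2}$, which correspond to shears, and the maps
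$$g\mapsto g_w=\sum_{n\ge0}\langle g,h_n\rangle w^nh_n$$
with $|w|=1$, which correspond to rotations. We use the last formula for all $|w|\le1$. If $g\in M^1$, then $w\mapsto g_w$ is the Poisson integral of its boundary values. So it is a continuous map from the closed disc to $M^1$, holomorphic in the interior. For $w\ne\pm1$ Mehler's formula states that
\begin{equation}\label{eq:mehler}
g_w(t)=\sqrt{\frac2{1-w^2}}\int_\R g(y)\exp\Big(\frac{4\pi wty-\pi(1+w^2)(t^2+y^2)}{1-w^2}\Big)\,dy .
\end{equation}

For continuous $f\in W$, the Zak transform
$$Zf(x,\omega)=\sum_{n\in\Z}f(x+n)e^{-2\pi in\omega}$$
is continuous, $1$-periodic in $\omega$, and satisfies $Zf(x+1,\omega)=e^{2\pi i\omega}Zf(x,\omega)$. We always count its zeros modulo $\Z^2$ and without multiplicity. If $Zf$ has no zero on the boundary of a translate of $[0,1]^2$, its winding number along this boundary is $1$. In particular there is at least one zero. For $\phi(t)=e^{\pi i\tau t^2}$ we have
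\begin{equation}\label{eq:theta}
Z\phi(x,\omega)=e^{\pi i\tau x^2}\vartheta(\tau x-\omega),\qquad\vartheta(v)=\sum_ne^{\pi i\tau n^2+2\pi inv}.
\end{equation}
Thus the only zero of $Z\phi$ is $(\frac12,\frac12)$, and the Jacobian there is nonzero.

For $y\notin\Z^2$, the Zak transform turns the frame operator of $\cG(f,\Z^2\cup(\Z^2+y))$ into multiplication by $|Zf(z)|^2+|Zf(z-y)|^2$. Therefore (cf.\ \cite{Fa})
\begin{equation}\label{eq:cosets}
\cG(f,\Z^2\cup(\Z^2+y))\text{ is a frame}\iff\text{no two zeros of $Zf$ differ by $y$}.
\end{equation}
For rectangular lattices we use the pre-Gramian $P_f(x)=\big(f(x+\alpha j-k/\beta)\big)_{j,k\in\Z}$ and the identity
\begin{equation}\label{eq:pregram}
A(f,\alpha\Z\times\beta\Z)=\beta^{-1}\inf_{x\in\R}\ \inf_{\|c\|_2=1}\|P_f(x)c\|_2^2 .
\end{equation}

Finally, with $g\in M^1$ we associate the entire function
$$G(s)=\int_\R g(t)e^{-\pi t^2+2\pi ts}\,dt,\qquad|G(s)|\le\|g\|_1e^{\pi(\Re s)^2}.$$
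Up to a zero-free factor this is the Bargmann transform, and $G(x-i\omega)=0$ if and only if $\langle g,\rho(x,\omega)\varphi\rangle=0$.

\begin{lemma}\label{lem:hudson}
Let $0\ne g\in M^1$.

(a) If $G$ has finitely many zeros, then $g$ is a polynomial times a Gaussian. If $G$ has no zeros, then $g$ is a Gaussian.

(b) If $g$ vanishes on $(-\infty,0]$ and $G$ has no zeros in $\Re s>0$, then $g$ has compact support.
\end{lemma}

Part (a) is Hudson's argument \cite{Hu}. Both parts are proved in the appendix.

\section{Characterization of the Gaussian by its Gabor frames}\label{sec:rigid}

We will use the argument principle in the following form. Consider a continuous family of functions in the disc algebra, indexed by a connected set. If none of them vanishes on the unit circle, then all of them have the same finite number of zeros in the disc, counted with multiplicity.

\subsection{Even windows}

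\begin{theorem}\label{thm:even}
Let $g\in M^1$ be even and let $p\ge1$ be an integer. Then $\cG(g,\Lambda)$ is a frame for every lattice with $\vol\Lambda=p/(p+1)$ if and only if $g$ is a Gaussian.
\end{theorem}

\begin{IEEEproof}
Gaussians have this property by \cite{Ly,SW} and \eqref{eq:cov}. Conversely, suppose that $g$ has it. Then so does every element of the set $\mathcal O$ of nonzero multiples of the functions $\mu(M)g$, and all these are even.
\medskip

\noindent\emph{Step 1. A determinant without zeros.} We claim that there are $r\ge1$ and uniformly bounded row vectors $v_{j,n}\in\R^r$, depending only on $p$, such that
\begin{equation}\label{eq:det}
\det\Big(f(j)e_j+\sum_{n>j}f(n)v_{j,n}\Big)_{j=1}^r\ne0\qquad\text{for all }f\in\mathcal O .
\end{equation}
Here the matrix is given by its rows, and $e_j$ is the $j$th unit vector.

For $p=1$, let $\tilde f=f(2\,\cdot)\in\mathcal O$. Since $\tilde f$ is even, $Z\tilde f(\frac12,\frac12)=0$. Since $\cG(\tilde f,\Z\times\frac12\Z)$ is a frame, \eqref{eq:cosets} gives $Z\tilde f(\frac12,0)\ne0$. Thus $f(1)+f(3)+f(5)+\dots\ne0$, which is \eqref{eq:det} with $r=1$.

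For $p\ge2$, put $q=p+1$ and $r=\lfloor p/2\rfloor$. Every vector $(c_1,\dots,c_r)$ extends uniquely to an odd sequence on $\Z$ with $c_{k+p}=(-1)^qc_k$. Each term of this sequence is $0$ or one of $\pm c_1,\dots,\pm c_r$. The sequence
$$b_j=\sum_{k\in\Z}c_kf(pj-qk)$$
is odd and satisfies $b_{j+q}=(-1)^qb_j$. It is therefore determined by $b_1,\dots,b_r$. (If $p$ is even, then $q=2r+1$. If $p$ is odd, then $q=2r+2$ and $b_{r+1}=0$.) For $1\le j\le r$ the number $|pj-qk|$ equals $j$ when $k=j$, and is at least $q-j>j$ otherwise. Each value occurs for at most two $k$. So the matrix of the map $(c_1,\dots,c_r)\mapsto(b_1,\dots,b_r)$ has the form in \eqref{eq:det}.

If this matrix were singular, the pre-Gramian $P_f(0)$ of the lattice $p\Z\times q^{-1}\Z$ would annihilate a nonzero periodic sequence $c$. The truncations $c^N$ of $c$ to $[-N,N]$ would satisfy $\|c^N\|_2^2\asymp N$ and, as $f\in W$, $\|P_f(0)c^N\|_2^2=o(N)$. By \eqref{eq:pregram} this contradicts the frame property.
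\medskip

\noindent\emph{Step 2. $G$ has finitely many zeros.} For $a>0$ and $|w|,|\zeta|\le1$ define
\begin{equation}\label{eq:E}
E(a,w,\zeta)=\det\Big(g_w(aj)e_j+\sum_{n>j}\zeta^{\,n^2-j^2}g_w(an)v_{j,n}\Big)_{j=1}^r .
\end{equation}
This function is continuous, and it belongs to the disc algebra in each of the variables $w$ and $\zeta$. Applying \eqref{eq:det} to $f(t)=e^{\pi iut^2}g_w(at)$ and setting $\zeta=e^{\pi iu}$, we see that $E\ne0$ whenever $|w|=|\zeta|=1$. Hence the number $m$ of zeros of $E(a,\cdot,\zeta)$ in the disc is finite, and is the same for all $a>0$ and $|\zeta|=1$.

We now put $w=s/a$ and let $a\to\infty$. By \eqref{eq:mehler},
$$e^{\pi a^2n^2}g_{w}(an)=\sqrt{\frac2{1-w^2}}\int_\R g(y)\exp\Big(\frac{4\pi sny-2\pi s^2n^2-\pi(1+w^2)y^2}{1-w^2}\Big)dy .$$
For $s$ in a compact set and $|w|\le\frac12$, this is bounded by $Ce^{Cn^2}$, and for fixed $n$ it converges uniformly to $\sqrt2\,e^{-2\pi n^2s^2}G(2ns)$. After multiplication of row $j$ in \eqref{eq:E} by $e^{\pi a^2j^2}$, the sum over $n>j$ therefore tends to zero, and
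$$E(a,s/a,1)\prod_{j=1}^re^{\pi a^2j^2}\ \longrightarrow\ \prod_{j=1}^r\sqrt2\,e^{-2\pi j^2s^2}G(2js)$$
locally uniformly in $\C$. The limit is not identically zero, so by Hurwitz's theorem it has at most $m$ zeros. By Lemma~\ref{lem:hudson}(a), $g(t)=Q(t)e^{\pi i\tau t^2+bt}$ with a polynomial $Q$. Since $g$ is even, $b=0$ and $Q$ is even.
\medskip

\noindent\emph{Step 3. The polynomial is constant.} After a dilation and multiplication by a chirp and a constant, we may assume that $g=h_d+\sum_{n<d}a_nh_n$, where $d=\deg Q$ is even. We form $E$ and $m$ with this $g$. Then $E(a,\cdot,\zeta)$ is a polynomial of degree at most $rd$. Its coefficient of $w^{rd}$ is the determinant $E_d(a,\zeta)$ obtained from \eqref{eq:E} by writing $h_d$ in place of $g_w$. As $a\to\infty$, the Gaussian decay gives
$$\frac{E(a,w,\zeta)}{\prod_jh_d(aj)}\to w^{rd},\qquad\frac{E_d(a,\zeta)}{\prod_jh_d(aj)}\to1,$$
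uniformly for $|w|,|\zeta|\le1$.

The first limit shows that $m=rd$. So the polynomial has full degree, that is, $E_d(a,\zeta)\ne0$, for all $a>0$ and $|\zeta|=1$. The second limit and the argument principle in the variable $\zeta$ now show that $E_d(a,\cdot)$ has no zeros in the disc for any $a>0$. In particular
$$\prod_{j=1}^rh_d(aj)=E_d(a,0)\ne0\qquad\text{for all }a>0 .$$
But $h_d$ has a positive zero if $d\ge2$. Hence $d=0$.
\end{IEEEproof}

Together with \cite{LN}, this shows that a non-Gaussian window in $M^1$ which is even or odd fails on lattices arbitrarily close to the critical density.

\begin{remark}\label{rem:sym}
Theorem~\ref{thm:even} is false without the symmetry assumption. Let $g=h_0+h_1$. Every $\mu(M)g$ is a multiple of some $f(t)=(t-c)e^{\pi i\tau t^2}$ with $c\ne0$. Put $L=\vartheta'/\vartheta$ and $v=\tau x-\omega$ as in \eqref{eq:theta}. Then $Zf(x,\omega)=0$ if and only if $L(v)=-2\pi i(x-c)$. If also $Zf(x,\omega-\frac12)=0$, then $v$ is a zero of $L(v)-L(v+\frac12)$. This elliptic function has order two and vanishes at $0$ and $\frac12$, so $v\in\tau\Z+\frac12\Z$. At such points $L(v)=-2\pi ix$, which contradicts $c\ne0$. By \eqref{eq:cosets} and \eqref{eq:cov}, $g$ generates a frame over every lattice of covolume $\frac12$. We do not classify the non-symmetric windows that generate frames over all lattices of covolume less than one.
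\end{remark}

\subsection{Windows without symmetry}

The Zak transform of $g$ with respect to the lattice $M\Z^2$ is, up to a change of variables, that of $\mu(M)^{-1}g$.

\begin{theorem}\label{thm:zak}
Let $g\in M^1$. If $Z(\mu(M)g)$ has exactly one zero for every $M\in\SL_2(\R)$, then $g$ is a Gaussian.
\end{theorem}

The main step is the following lemma.

\begin{lemma}\label{lem:wind}
Let $g$ satisfy the hypothesis of Theorem~\ref{thm:zak}. Assume that no $g_w$ with $|w|=1$ vanishes identically on $(0,\infty)$ or on $(-\infty,0)$. Then $\langle g,\varphi\rangle\ne0$.
\end{lemma}

The proof, which is in the appendix, runs as follows. We move the zero of the Zak transform of $g$ onto that of $\varphi$ and divide. The quotient assigns a winding number to each loop of lattices. This number is zero for a loop of shears, and such loops generate the fundamental group of the space of lattices. So it is also zero for a loop of rotations, and the argument principle at $w=0$ gives the claim.

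\begin{IEEEproof}[Proof of Theorem~\ref{thm:zak}]
The hypothesis is preserved by metaplectic operators and time-frequency shifts, and for $|w|=1$ the function $(\rho(-z)g)_w$ is a time-frequency shift of $g_w$. Suppose first that no $g_w$ with $|w|=1$ vanishes on a half-line. Then Lemma~\ref{lem:wind} applies to $\rho(-z)g$ for every $z$. Hence $G$ has no zeros, and $g$ is a Gaussian by Lemma~\ref{lem:hudson}(a).

Otherwise, since $g_{-w}(t)=g_w(-t)$, we may replace $g$ by a translate of some $g_w$ and assume that $\inf\operatorname{supp}g=0$. The support is unbounded, because otherwise $Z(D_ag)$ would vanish on a strip for large $a$. For $|w|=1$, $w\ne\pm1$, formula \eqref{eq:mehler} shows that $g_w$ is, up to a chirp and a change of scale, the Fourier transform of a nonzero $L^2$-function supported on a half-line. Such a function does not vanish on any interval. So Lemma~\ref{lem:wind} applies to $\rho(-x,-\omega)g$ for all $x>0$ and $\omega\in\R$. Thus $G$ has no zeros in $\Re s>0$, and $g$ has compact support by Lemma~\ref{lem:hudson}(b). This contradiction rules out the second case.
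\end{IEEEproof}

\begin{corollary}\label{cor:converse}
For $g\in M^1$ the following are equivalent.

(a) $g$ is a Gaussian.

(b) $\cG(g,\Gamma)$ is a frame for every separated set $\Gamma\subset\R^2$ of lower Beurling density greater than one.

(c) $\cG(g,\Gamma)$ is a frame whenever $\Gamma$ is the union of two distinct cosets of a lattice of covolume one.
\end{corollary}

\begin{IEEEproof}
The implication (a)$\Rightarrow$(b) is the theorem of \cite{Ly,SW} combined with \eqref{eq:cov}, and (b)$\Rightarrow$(c) is clear. If (c) holds, then by \eqref{eq:cov} and \eqref{eq:cosets} no $Z(\mu(M)g)$ has two zeros, and Theorem~\ref{thm:zak} gives (a).
\end{IEEEproof}

\section{Lower frame bounds near the critical density}\label{sec:limit}

The zeros of the Zak transform also decide how fast a frame degenerates at the critical density. We write
$$J_f(z)=\Im\big(\overline{\partial_xZf(z)}\,\partial_\omega Zf(z)\big)$$
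for the Jacobian of $Zf$, regarded as a map from $\R^2$ to $\R^2$. To include windows such as $e^{-|t|}$, we work in the space $W^1$ of locally Lipschitz functions with finite norm $\|(1+|t|)f\|_W+\|f'\|_W$. Multiplication by $t$ and differentiation are bounded from $M^1_1$ to $M^1$. Therefore $M^1_1$ consists of $C^1$-functions and embeds into $W^1$.

\begin{proposition}\label{prop:semi}
Let $f_m\to f$ in $W^1$ and $0<\eps_m\to0$. Let $z_m$ be zeros of $Zf_m$ which converge to $z_0=(x_0,\omega_0)$, and assume that $f$ is $C^1$ near each point of $x_0+\Z$. Put $A_m=A(f_m,(1-\eps_m)\Z\times\Z)$ and $J_+=\max\{J_f(z_0),0\}$. Then
$$\limsup_{m\to\infty}A_m/\eps_m\le J_+/\pi .$$
If $z_0$ is the only zero of $Zf$, then $A_m/\eps_m\to J_+/\pi$.
\end{proposition}

For $\alpha=1-\eps$ and $\beta=1$, the pre-Gramian is a slowly varying convolution operator with symbol $Zf(x-\eps k,\omega)$. Near a zero with positive Jacobian it acts like a creation operator $L$ with $L^*L-LL^*=\eps J_f/\pi$. The appendix turns this picture into a proof.

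\begin{theorem}\label{thm:limit}
Let $g\in M^1_1$, $M\in\SL_2(\R)$ and $f=\mu(M)^{-1}g$. Let $\Lambda$ tend to $M\Z^2$ through lattices of covolume less than one. If $Zf$ has exactly one zero $z_0$, then
$$\lim\frac{A(g,\Lambda)}{1-\vol\Lambda}=\frac{|J_f(z_0)|}\pi .$$
If $Zf$ has more than one zero, then the lower limit of this quotient is $0$.
\end{theorem}

\begin{IEEEproof}
A sequence of such lattices can be written as $\Lambda_m=M_m\big((1-\eps_m)\Z\times\Z\big)$, with $M_m\to M$ in $\SL_2(\R)$ and $\eps_m=1-\vol\Lambda_m$. With suitable phases, $f_m=\mu(M_m)^{-1}g$ converges to $f$ in $W^1$, and $A(g,\Lambda_m)=A_m$ by \eqref{eq:cov}.

Suppose that $z_0$ is the only zero of $Zf$. Each $Zf_m$ has a zero, and by uniform convergence these zeros tend to $z_0$ modulo $\Z^2$. The index of $z_0$ is $1$, so $J_f(z_0)\ge0$. Proposition~\ref{prop:semi} gives the limit.

If all zeros of $Zf$ have positive Jacobian, then they are isolated and of index $1$. Their indices add up to $1$, so there is only one of them. Hence, if there are several zeros, one of them has $J_f\le0$. We apply Proposition~\ref{prop:semi} to this zero, with $f_m=f$.
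\end{IEEEproof}

Theorems~\ref{thm:zak} and~\ref{thm:limit} and formula \eqref{eq:theta} give a characterization which involves only lattices and needs no symmetry.

\begin{corollary}
A window $g\in M^1_1$ is a Gaussian if and only if
$$\liminf_{\Lambda\to\Lambda_0,\ \vol\Lambda<1}\ \frac{A(g,\Lambda)}{1-\vol\Lambda}>0$$
for every lattice $\Lambda_0$ of covolume one.
\end{corollary}

\section{Gabor frames of totally positive functions and their duals}\label{sec:tp}

We take Schoenberg's factorization \cite{Sch} as the definition.

\begin{definition}
A function $g\in L^1(\R)$ is totally positive (TP) if
\begin{equation}\label{eq:tp}
\hat g(\omega)=Ce^{-\eta\omega^2}e^{-2\pi i\delta\omega}\prod_{\nu\ge1}\frac{e^{2\pi i\delta_\nu\omega}}{1+2\pi i\delta_\nu\omega}
\end{equation}
with $C>0$, $\eta\ge0$, $\delta,\delta_\nu\in\R$ and $0<\eta+\sum\delta_\nu^2<\infty$. It has type $N$ if $\eta=0$ and exactly $N$ of the $\delta_\nu$ are nonzero.
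\end{definition}

The only discontinuous TP functions are those of type $1$, the one-sided exponentials. A function of type $2$ is, after a translation, a continuous function which is an exponential polynomial on each of the half-lines $\pm t>0$. In all other cases $\hat g$ is holomorphic and $O((1+|\omega|)^{-3})$ in a strip, so $g\in C^1$. Thus for every continuous TP function, $g$ and $g'$ decay exponentially, $g\in M^1$, and $a\mapsto D_ag$ is continuous in $W^1$ (for type $2$, after the translation). We use two known results.

\begin{theorem}\label{thm:known}
Let $g$ be a continuous TP function.

(a) {\rm(\cite{VU}; see also \cite{KS,K15})} $Zg$ has exactly one zero, and it is of the form $(x_0,\frac12)$.

(b) {\rm(\cite{DGLST})} $\cG(g,\alpha\Z\times\beta\Z)$ is a frame if and only if $\alpha\beta<1$.
\end{theorem}

\begin{lemma}\label{lem:simple}
Let $g$ be a continuous TP function and $Zg(x_0,\frac12)=0$. Then $g$ is $C^1$ near each point of $x_0+\Z$, and
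$$\sum_n(-1)^ng'(x_0+n)\ne0,\qquad\sum_n(-1)^nn\,g(x_0+n)\ne0 .$$
\end{lemma}

\begin{IEEEproof}
For Gaussians this follows from \eqref{eq:theta}. Otherwise we may assume $\delta_1\ne0$, and then $g_1=g+\delta_1g'$ is TP by \eqref{eq:tp}. Put $F=Zg(\cdot,\frac12)$ and $F_1=Zg_1(\cdot,\frac12)=F+\delta_1F'$. Both are real-valued. From $F(x_0)=F(x_0+1)=0$ we get
\begin{equation}\label{eq:rolle}
\int_{x_0}^{x_0+1}e^{x/\delta_1}F_1(x)\,dx=0 .
\end{equation}
If $g_1$ is continuous, then $F_1$ has a zero in $(x_0,x_0+1)$, so $F_1(x_0)\ne0$ by Theorem~\ref{thm:known}(a). Otherwise $g$ has type $2$, and we may assume that $g_1$ is a one-sided exponential with its jump at $0$. Then $F_1$ is a nonzero multiple of an exponential on each interval $(n,n+1)$. So \eqref{eq:rolle} forces $x_0\notin\Z$, and again $F_1(x_0)\ne0$. This proves the smoothness claim and $F'(x_0)\ne0$.

Next consider $\Phi(x,s)=\sum_n(-1)^ng(x+n)e^{-sn}$, which is holomorphic for small $s\in\C$. For small real $\sigma$, the function $e^{-\sigma t}g(t)$ is again continuous and TP. By Theorem~\ref{thm:known}(a) with $\sigma=\Re s$, we have $\Phi(x,s)\ne0$ for all real $x$ and all small non-real $s$. Write $\Phi(x_0,s)=bs^k+O(s^{k+1})$ with $b\ne0$ and $k\ge1$. As $\lambda\downarrow0$,
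$$\lambda^{-k}\Phi(x_0\pm\lambda^k,\lambda s)\to bs^k\pm F'(x_0)$$
locally uniformly in $s$. By Hurwitz's theorem, both limit polynomials have only real zeros. Since $F'(x_0)\ne0$, this forces $k=1$, which is the second assertion.
\end{IEEEproof}

\begin{theorem}\label{thm:tp}
Let $g$ be a continuous TP function and $a>0$. Let $\xi\in[0,a)$ be the solution of $\sum_n(-1)^ng(\xi+an)=0$. As $(\alpha,\beta)\to(a,1/a)$ with $\alpha\beta<1$,
$$\frac{A(g,\alpha\Z\times\beta\Z)}{1-\alpha\beta}\ \longrightarrow\ \kappa_g(a)=2a^2\Big|\sum_n(-1)^ng'(\xi+an)\Big|\,\Big|\sum_n(-1)^nn\,g(\xi+an)\Big|>0 .$$
Consequently, for every compact set $\mathcal K\subset(0,\infty)^2$ there are $c,C>0$ such that
$$c\,(1-\alpha\beta)\le A(g,\alpha\Z\times\beta\Z)\le C\,(1-\alpha\beta)\qquad\text{for all }(\alpha,\beta)\in\mathcal K\text{ with }\alpha\beta<1 .$$
\end{theorem}

\begin{IEEEproof}
The statement is invariant under translations of $g$, and $A(g,\alpha\Z\times\beta\Z)=A(D_{1/\beta}g,\alpha\beta\Z\times\Z)$. Let $(\alpha_m,\beta_m)\to(a,1/a)$. Then $f_m=D_{1/\beta_m}g$ converges in $W^1$ to the TP function $f=D_ag$, and the zeros of $Zf_m$ converge modulo $\Z^2$ to the only zero $z_0=(\xi/a,\frac12)$ of $Zf$. At $z_0$, the derivative $\partial_xZf$ is real and $\partial_\omega Zf$ is imaginary, so $|J_f(z_0)|=\pi\kappa_g(a)$. This number is nonzero by Lemma~\ref{lem:simple}, and $J_f(z_0)>0$ because the index of $z_0$ is $1$. Proposition~\ref{prop:semi} gives the limit.

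Near a point with $\alpha\beta<1$, the lower frame bound stays away from zero, by Theorem~\ref{thm:known}(b) and the continuous dependence of $\gamma^\circ\in M^1$ on the lattice \cite{FK}. Moreover $A\le B\le C\|g\|_W^2$ on $\mathcal K$. The two-sided estimate follows by compactness.
\end{IEEEproof}

The limit formula does not use Theorem~\ref{thm:known}(b). Near the hyperbola $\alpha\beta=1$ it gives an independent proof of the frame property.

\begin{example}
For $g(t)=e^{-|t|}$ we have $\xi=a/2$, and summation of the geometric series gives
$$\kappa_g(a)=\frac{a^2\tanh(a/2)}{\cosh^2(a/2)} .$$
This window generates a frame over every rectangular lattice of covolume less than one. By Theorem~\ref{thm:even}, it fails on a non-rectangular lattice of each covolume $\frac12,\frac23,\frac34,\dots$.
\end{example}

\begin{corollary}\label{cor:dual}
Let $g$ be a continuous TP function and let $\mathcal K\subset(0,\infty)^2$ be compact. There are $c,C>0$ such that, for $(\alpha,\beta)\in\mathcal K$ with $\eps=1-\alpha\beta>0$,
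$$c\,\eps^{-1}\le B/A\le C\eps^{-1}\qquad\text{and}\qquad\big\|e^{c\sqrt\eps\,|t|}\gamma^\circ\big\|_2\le C\eps^{-1/2}.$$
\end{corollary}

\begin{IEEEproof}
The first claim follows from Theorem~\ref{thm:tp} and $\|g\|_2^2\le B\le C\|g\|_W^2$. For the second we use the Combes--Thomas method. Let $\cC_h$ be the analysis operator of a window $h$, so that $\|\cC_h\|\le C\|h\|_W$ on $\mathcal K$. For $\theta\in\C$ put $g^\theta=e^{\theta t}g$ and $\cS_\theta=\cC_{g^\theta}^*\,\cC_{g^{-\bar\theta}}$. Both are holomorphic for small $\theta$, and $\|\cC_{g^\theta}-\cC_g\|\le C|\theta|$. By Theorem~\ref{thm:tp}, this is at most $\frac14\sqrt A$ for $|\theta|<2c\sqrt\eps$, if $c$ is small. For such $\theta$,
$$\Re\langle\cS_\theta f,f\rangle\ge\tfrac7{16}\|\cC_gf\|_2^2\ge\tfrac7{16}A\|f\|_2^2 .$$
So $\gamma_\theta=\cS_\theta^{-1}g^\theta$ is holomorphic with values in $L^2$. It equals $e^{\theta t}\gamma^\circ$ for imaginary $\theta$. By testing against compactly supported functions we see that this holds for all $|\theta|<2c\sqrt\eps$. Finally,
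$$\tfrac7{16}\|\cC_g\gamma_\theta\|_2^2\le|\langle g^\theta,\gamma_\theta\rangle|\le\|\cC_{g^\theta}\gamma_\theta\|_2\le\tfrac54\|\cC_g\gamma_\theta\|_2 ,$$
and hence $\|\gamma_\theta\|_2\le3A^{-1/2}$. Now take $\theta=\pm c\sqrt\eps$.
\end{IEEEproof}

\begin{remark}
The Schulz iteration analyzed in \cite{KSG}, started with the scaling $1/B$, has residual $(1-A/B)^{2^k}$ after $k$ steps. For every continuous TP window it therefore needs $\log_2(1/\eps)+O(1)$ steps to reach a fixed residual. Moreover, up to a fixed $L^2$-error, $\gamma^\circ$ can be truncated to an interval of length $O(\eps^{-1/2}\log(1/\eps))$ as $\eps\to0$. The exact dual windows of \cite{KSG} are computed on intervals whose length is at least of order $1/\eps$.
\end{remark}

\section*{Appendix}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:hudson}]
(a) The function $G$ has order at most two. By Hadamard's theorem, $G=Qe^{Q_1}$ with polynomials $Q,Q_1$ and $\deg Q_1\le2$. Now $G(-i\omega)$ is the Fourier transform of $ge^{-\pi t^2}$. It lies in $L^2$, so it is a polynomial times a Gaussian. Hence $ge^{-\pi t^2}$ is a polynomial of degree $\deg Q$ times a Gaussian. Since $g\in L^2$, the same is true of $g$.

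(b) Let $\|g\|_1=1$. Then $|G|\le e^\pi$ for $\Re s\le1$. Write $s=x+iy=re^{i\theta}$ and $v(s)=\log|G(1+s)|$. For $x>-1$ this function is harmonic, and $v\le\pi(1+x)^2$. Since $G(1+\cdot)$ is bounded in the left half-plane and not identically zero, $v(iy)/(1+y^2)$ is integrable. Let $u\ge0$ be the Poisson integral of $\pi-v(iy)$ in the right half-plane. Harnack's inequality gives $u\le Cr/\cos\theta$ for $r\ge1$.

The harmonic function $h=v-\pi+u$ vanishes continuously on the imaginary axis. By reflection,
$$h=\sum_{n\ge1}b_nr^n\sin n(\theta+\tfrac\pi2).$$
For $|\theta|<\frac\pi2$ and $r\ge1$ we have $h\cos\theta\le Cr^2$, and $\int_{-\pi/2}^{\pi/2}h\cos\theta\,d\theta=\frac\pi2b_1r$. Therefore $\int_{-\pi/2}^{\pi/2}|h|\cos\theta\,d\theta=O(r^2)$. Since $|\sin n(\theta+\frac\pi2)|\le n\cos\theta$, it follows that $b_n=0$ for $n\ge3$. So $h=x(b+b'y)$ with real $b,b'$.

We divide the inequality $h\le\pi(1+x)^2+u$ by $r^2$ and let $r\to\infty$. This gives $b'\sin\theta\le\pi\cos\theta$ for all $|\theta|<\frac\pi2$, so $b'=0$. Hence $v\le\pi+bx$ for $x\ge0$, and $G$ is of exponential type. By the Paley--Wiener theorem, $ge^{-\pi t^2}$ has compact support.
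\end{IEEEproof}
\medskip

\begin{IEEEproof}[Proof of Lemma~\ref{lem:wind}]
Suppose that $Zf$ has exactly one zero $(x_0,\omega_0)$. For $x\notin x_0+\Z$, the winding number of the loop $\omega\mapsto Zf(x,\omega)$ is locally constant in $x$, and it increases by one when $x$ does. So it is zero precisely on an open interval $I(f)$ of length one. Note that
\begin{equation}\label{eq:dom}
|f(x)|>\sum_{n\ne0}|f(x+n)|\quad\Longrightarrow\quad x\in I(f).
\end{equation}

\noindent\emph{Step 1. A quotient of Zak transforms.} Let $X=\SL_2(\R)/\SL_2(\Z)$ be the space of lattices of covolume one. Consider the functional
$$\ell(f)=\sum_n(-1)^nf(n+\tfrac12),\qquad f\in M^1 .$$
It changes only by a constant phase under $f\mapsto\rho(k)f$ with $k\in\Z^2$, under $f\mapsto e^{\pi it^2}f$, and, by Poisson summation, under $f\mapsto\hat f$. The last two operators correspond to generators of $\SL_2(\Z)$. So $\ell_\Lambda=\ell\circ\mu(M)^{-1}$ depends, up to a phase, only on $\Lambda=M\Z^2$. For $c\in\R^2$ and $z\notin\Lambda$ we set
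$$R(\Lambda,c,z)=\frac{\ell_\Lambda\big(\rho(-z)\rho(-c)g\big)}{\ell_\Lambda\big(\rho(-z)\varphi\big)} .$$
The phases cancel, so $R$ is well defined, continuous, and $\Lambda$-periodic in $z$. To express it in coordinates, put $f=\mu(M)^{-1}g$, $\phi=\mu(M)^{-1}\varphi$, $c=M(c_1,c_2)$ and $z=M(x-\frac12,\omega-\frac12)$. Then
\begin{equation}\label{eq:R}
R(\Lambda,c,z)=e^{-\pi ic_1c_2-2\pi ic_2x}\ \frac{Zf(x+c_1,\omega+c_2)}{Z\phi(x,\omega)} .
\end{equation}
By \eqref{eq:theta}, the denominator vanishes exactly for $z\in\Lambda$.

Since $Zf$ has one zero, the vectors $c$ for which $R(\Lambda,c,\cdot)$ has no zeros on the punctured torus $(\R^2\setminus\Lambda)/\Lambda$ form a single coset of $\Lambda$. Adding $(k,l)\in\Z^2$ to $(c_1,c_2)$ multiplies \eqref{eq:R} by a constant times $e^{2\pi i(k\omega-lx)}$. So exactly one vector $c(\Lambda)$ in this coset gives winding number zero along both circles $x=0$ and $\omega=0$. These circles generate the fundamental group of the punctured torus.

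The zero of $Zf$ is unique and hence depends continuously on $M$. As winding numbers are locally constant, $c(\Lambda)$ is continuous on $X$. The loop $\omega\mapsto Z\phi(0,\omega)$ is even, so its winding number is zero. Therefore the coordinate $c_1$ of $c(\Lambda)$ satisfies
\begin{equation}\label{eq:c1}
c_1\in I(f).
\end{equation}

\noindent\emph{Step 2. Winding numbers of loops of lattices.} The punctured tori form a fiber bundle over $X$ with connected fibers. On its total space, $R(\Lambda,c(\Lambda),z)$ is continuous and has no zeros, and its winding number along every loop in a fiber is zero. By the homotopy sequence of the bundle, the winding number descends to a homomorphism $\nu:\pi_1(X)\to\Z$. By continuity in $y$, this homomorphism is the same for all windows $\rho(y)g$.

Let $(M_t)_{0\le t\le1}$ be a path such that $M_0^{-1}M_1$ lies in $\SL_2(\Z)$ and is congruent to the identity modulo $2$. Let $\Lambda_t$, $f_t$, $\phi_t$ be as in Step~1. We claim:
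\begin{equation}\label{eq:nu}
\text{if $0\in I(f_t)$ for all $t$, then $\nu([\Lambda_t])$ is the winding number of } t\mapsto\frac{Zf_t(0,0)}{Z\phi_t(0,0)} .
\end{equation}
Indeed, $z_t=-M_t(\frac12,\frac12)$ defines a closed lift of the loop $\Lambda_t$. For each $\sigma\in[0,1]$, the curve $t\mapsto R(\Lambda_t,\sigma c(\Lambda_t),z_t)$ is closed. By \eqref{eq:c1} we have $\sigma c_1\in I(f_t)$, so by \eqref{eq:R} this curve avoids $0$. Comparing $\sigma=1$ with $\sigma=0$ gives \eqref{eq:nu}.
\medskip

\noindent\emph{Step 3. Shears.} We show that $\nu=0$. For this purpose we may translate $g$ so that $g(0)\ne0$. Take
$$M_t=\begin{pmatrix}a&0\\0&1/a\end{pmatrix}\begin{pmatrix}1&0\\-2t&1\end{pmatrix},\qquad f_t(y)=e^{2\pi ity^2}D_ag(y),\qquad\phi_t(y)=e^{2\pi ity^2}D_a\varphi(y).$$
For large $a$, \eqref{eq:tail} and \eqref{eq:dom} show that $0\in I(f_t)$ for all $t$, and that the quotient in \eqref{eq:nu} is uniformly close to $g(0)/\varphi(0)$. So $\nu$ vanishes on this loop. By deforming $a$ to $1$, we see that it is freely homotopic to the shear loop $t\mapsto\left(\begin{smallmatrix}1&0\\-t&1\end{smallmatrix}\right)\Z^2$ traversed twice. Hence $\nu$ vanishes on the shear loop.

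The group $\pi_1(X)$ is the preimage of $\SL_2(\Z)$ in the universal cover of $\SL_2(\R)$. It is the braid group on three strands, and its two standard generators are the lower and the upper shear loop, which are conjugate \cite[\S10]{Mi}. Thus $\nu=0$.
\medskip

\noindent\emph{Step 4. Rotations.} We return to the given $g$. For each $w_0$ on the unit circle there are $x_-<0<x_+$ with $g_{w_0}(x_\pm)\ne0$. By \eqref{eq:tail} and \eqref{eq:dom}, the interval $I(D_ag_w)$ contains $x_\pm/a$, and hence $0$, for all large $a$ and all $w$ on an arc around $w_0$. By compactness, there is an $a$ such that $0\in I(D_ag_w)$ for all $|w|=1$.

We apply \eqref{eq:nu} to the closed path in $\SL_2(\R)$ for which $f_t=D_ag_w$ with $w=e^{2\pi it}$, and $\phi_t=D_a\varphi$. Since $\nu=0$, the function
$$w\mapsto\sum_{n\in\Z}g_w(an)$$
has no zeros on the unit circle and has winding number zero. It belongs to the disc algebra, so it has no zeros in the disc. Its value at $w=0$ is $\langle g,\varphi\rangle\sum_n\varphi(an)$.
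\end{IEEEproof}
\medskip

\begin{IEEEproof}[Proof of Proposition~\ref{prop:semi}]
Modulations act continuously on $W^1$. They shift the zeros of the Zak transform in $\omega$, and they change neither the frame bounds nor the Jacobian at a zero. So we may assume that $z_m=(x_m,0)$ and $\omega_0=0$. We write $\eps=\eps_m$, $\alpha=1-\eps\ge\frac12$, $d_1=\partial_xZf(z_0)$, $d_2=\partial_\omega Zf(z_0)$ and $J=\Im(\bar d_1d_2)$.

From $\|f_m'-f'\|_W\to0$ and dominated convergence we get
\begin{equation}\label{eq:taylor}
\sum_n\sup_{|y|\le\delta}\big|f_m(x_m+y+n)-f_m(x_m+n)-yf'(x_0+n)\big|=o(\delta)\qquad(m\to\infty,\ \delta\to0).
\end{equation}
Also $\partial_\omega Zf_m$ converges locally uniformly to the continuous function $\partial_\omega Zf$. Hence
\begin{equation}\label{eq:lin}
Zf_m(x_m+y,\omega)=d_1y+d_2\omega+o(|y|+|\omega|)\qquad(m\to\infty,\ (y,\omega)\to0).
\end{equation}

\noindent\emph{Step 1. Expansion of the pre-Gramian.} Fix $K>0$. Let $|x-x_m|\le\frac12$, and let $c$ be a unit vector supported in $|k|\le K\eps^{-1/2}$. Put $P=P_{f_m}(x)$, and let $Y$ be multiplication by $y_k=x-x_m-\eps k$. Then
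$$(Pc)_j=\sum_nf_m(x_m+y_{j-n}+\alpha n)\,c_{j-n}.$$
For large $m$, replacing $\alpha n$ by $n$ changes $Pc$ in norm by at most
$$\sum_n\sup_{|y|\le1}|f_m(x_m+y+\alpha n)-f_m(x_m+y+n)| .$$
Let $N=\delta\eps^{-1/2}$ with fixed $\delta>0$. The terms with $|n|\le N$ contribute at most $C\eps N=C\delta\sqrt\eps$. The others contribute $o(1/N)$, because $(1+|t|)f_m$ converges in $W$. As $\delta$ is arbitrary, the change is $o(\sqrt\eps)$.

Write $\hat c(\omega)=\sum_kc_ke^{-2\pi ik\omega}$, and measure errors in $L^2(-\frac12,\frac12)$. On the support of $c$ we have $|x_m+y_k-x|\le K\sqrt\eps$, and therefore
\begin{equation}\label{eq:e1}
\widehat{Pc}=Zf_m(x,\cdot)\,\hat c+O(\sqrt\eps).
\end{equation}
If moreover $x-x_m=O(\sqrt\eps)$, then \eqref{eq:taylor} gives
\begin{equation}\label{eq:e2}
\widehat{Pc}=Zf_m(x_m,\cdot)\,\hat c+\partial_xZf(x_0,\cdot)\,\widehat{Yc}+o(\sqrt\eps),\qquad\widehat{Yc}=(x-x_m)\hat c+\frac\eps{2\pi i}\,\hat c\,' .
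\end{equation}
The error terms may depend on $K$.
\medskip

\noindent\emph{Step 2. The upper estimate.} On Schwartz functions of $\xi\in\R$ consider the operator
$$L=\frac{d_1}{2\pi i}\frac d{d\xi}+d_2\,\xi .$$
A direct computation gives $L^*L-LL^*=J/\pi$, and this commutator is unchanged when a constant is added to $L$. Thus
\begin{equation}\label{eq:comm}
\|(L+\lambda)v\|_2^2=\|(L+\lambda)^*v\|_2^2+\frac J\pi\|v\|_2^2,\qquad\lambda\in\C .
\end{equation}
If $J>0$, then $L^*$ annihilates a Gaussian, and if $J<0$, then $L$ does. If $J=0$, then $L$ is a multiple of an operator which is metaplectically equivalent to multiplication by $\xi$. In all cases $\inf_{\|v\|_2=1}\|Lv\|_2^2=J_+/\pi$, and by density it suffices to take $v=\hat u$ with $u\in C_c^\infty(\R)$.

Given such a $u$ with $\|u\|_2=1$, let $x=x_m$ and $c_k=\eps^{1/4}u(\sqrt\eps\,k)$. Then $\|c\|_2\to1$. By Poisson summation, $\hat c(\omega)=\eps^{-1/4}v(\omega/\sqrt\eps)$ on $[-\frac12,\frac12]$, up to an error whose $C^1$-norm is smaller than any power of $\eps$. We substitute $\omega=\sqrt\eps\,\xi$ in \eqref{eq:e2}. By \eqref{eq:lin}, the bound $|Zf_m(x_m,\omega)|\le C|\omega|$ and dominated convergence, $\|Pc\|_2^2/\eps\to\|Lv\|_2^2$. With \eqref{eq:pregram} this proves the first assertion, and also the second one if $J\le0$.

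From now on we assume that $J>0$ and that $z_0$ is the only zero.
\medskip

\noindent\emph{Step 3. Localization.} By \eqref{eq:pregram} there are $x$ and a unit vector $b$ such that $P=P_{f_m}(x)$ satisfies $\|Pb\|_2\le\sqrt{A_m}+\eps$. Fix a smooth real function $\chi$ supported in $[-\frac12,\frac12]$ with $\int\chi^2=1$. Put $T=K\eps^{-1/2}$ and $\chi_y(t)=T^{-1/2}\chi((t-y)/T)$. Then
$$\int\chi_y(t)^2\,dy=1,\qquad\int|\chi_y(t)-\chi_y(t')|^2\,dy\le C\,|t-t'|^2/T^2 .$$
With $t_j=x+\alpha j$ and $(\chi_yb)_k=\chi_y(k)b_k$ we have
$$(P\chi_yb)_j=\chi_y(t_j)(Pb)_j+\sum_k\big(\chi_y(k)-\chi_y(t_j)\big)f_m(t_j-k)\,b_k .$$
Minkowski's inequality and Schur's test for the matrix $\big(|t_j-k|\,|f_m(t_j-k)|\big)_{j,k}$ give
$$\Big(\int\|P\chi_yb\|_2^2\,dy\Big)^{1/2}\le\|Pb\|_2+C_0/T,$$
where $C_0$ is independent of $m$ and $K$. Since $\int\|\chi_yb\|_2^2\,dy=1$, for some $y$ the unit vector $c=\chi_yb/\|\chi_yb\|_2$ satisfies
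\begin{equation}\label{eq:loc}
\|Pc\|_2\le\sqrt{A_m}+\eps+C_0\sqrt\eps/K .
\end{equation}
A shift of the index $k$ changes $x$ by an integer, and a shift of $j$ changes $x$ by a multiple of $\alpha$. So for large $m$ we may assume that $c$ is supported in $|k|\le T$ and that $|x-x_m|\le\frac12$. Then Step~1 applies.
\medskip

\noindent\emph{Step 4. The lower estimate.} We use \eqref{eq:lin} and $J\ne0$ near the zero, and uniform convergence away from it. They give a constant $c_0>0$ such that, for large $m$,
$$|Zf_m(x_m+y,\omega)|\ge c_0(|y|+|\omega|)\qquad\text{for }|y|,|\omega|\le\tfrac12 .$$
By \eqref{eq:loc} and Step~2, $\|Pc\|_2=O(\sqrt\eps)$. Hence \eqref{eq:e1} yields
\begin{equation}\label{eq:conc}
|x-x_m|+\|\omega\hat c\|_2=O(\sqrt\eps).
\end{equation}
In particular, \eqref{eq:e2} holds and $\|Yc\|_2=O(\sqrt\eps)$.

Let $\psi$ be a smooth function supported in $[-2,2]$, with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$. Put $\psi_\eps(\omega)=\psi(\eps^{-1/4}\omega)$ and $v(\xi)=\eps^{1/4}(\psi_\eps\hat c)(\sqrt\eps\,\xi)$. Then $v\in C_c^\infty(\R)$, and $\|v\|_2\to1$ by \eqref{eq:conc}. We multiply \eqref{eq:e2} by $\psi_\eps$. On the support of $\psi_\eps$ we may replace $Zf_m(x_m,\omega)$ by $d_2\omega$ and $\partial_xZf(x_0,\omega)$ by $d_1$. By \eqref{eq:lin} and \eqref{eq:conc}, the resulting error is $o(\sqrt\eps)$. Moving $\psi_\eps$ inside the derivative costs $O(\eps^{3/4})$. With $\lambda=d_1(x-x_m)/\sqrt\eps$, we obtain from \eqref{eq:comm}
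$$\eps^{-1/2}\|Pc\|_2\ge\|(L+\lambda)v\|_2-o(1)\ge\sqrt{J/\pi}-o(1).$$
Together with \eqref{eq:loc} this gives $\liminf_m\sqrt{A_m/\eps_m}\ge\sqrt{J/\pi}-C_0/K$. Letting $K\to\infty$ completes the proof.
\end{IEEEproof}

\end{document}
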